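# Optimal smooth parametrizations in $\mathbb R_{\mathrm{an,exp}}$ and Pila's mildness conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every family of subsets of $[-1,1]^n$ of dimension at most $m$, definable in $\mathbb R_{\mathrm{an,exp}}$, has $C^r$-parametrizations with $O((\log r)^m)$ charts, and this order is optimal. It also has a uniform finite parametrization by maps whose $k$-th derivatives are bounded by $k!\,(\log(e+k))^{(1+\varepsilon)k}$, and this fails for $\varepsilon=0$. In $\mathbb R_{\exp}$ the number of charts is polynomial in the degree, which proves Pila's conjecture on mild parametrization.

## 1. Introduction

Let $I=(0,1)$, and let $X\subset[-1,1]^n$ have dimension at most $m$, where $m\ge1$. A *$C^r$-chart* is a $C^r$ map $\phi:I^m\to X$ whose components satisfy $|\partial^\alpha\phi|\le\alpha!$ for $|\alpha|\le r$. Let $N_r(X)$ be the least number of $C^r$-charts covering $X$. Our results also hold with $|\alpha|!$ in place of $\alpha!$, which is the normalization of [VH1]. Following Pila [P1, P2], a smooth map is *$(A,C)$-mild* if $|\partial^\alpha\phi|\le\alpha!\,(A|\alpha|^C)^{|\alpha|}$ for all $\alpha$.

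### Previous results

Yomdin [Y1] and Gromov [Gr] proved that $N_r$ is bounded in semialgebraic families. Pila and Wilkie [PW] extended this to all o-minimal structures, without control in $r$.

For families in $\mathbb R_{\mathrm{an}}^{\mathrm{pow}}$, Cluckers, Pila and Wilkie [CPW] proved $N_r\le r^{O(1)}$. Van Hille obtained $O(r^{m^3})$ in [VH1] and $O(r^m)$ in [VH2]. Binyamini and Novikov [BN] proved $O(r^m)$ in $\mathbb R_{\mathrm{an}}$, with a constant polynomial in the degree for semialgebraic sets. Carmon [Ca] extended the polynomial bound to analytically generated sharply o-minimal structures, which are reducts of $\mathbb R_{\mathrm{an}}$.

A single bounded subanalytic set has a mild parametrization with $C=0$ [JMT], but this is not uniform in families [Y2]. Uniform mild parametrizations are known with $C=2$ in $\mathbb R_{\mathrm{an}}$ [BN]. In $\mathbb R_{\mathrm{an}}^{\mathrm{pow}}$ they are known for every $C>1$, and for curves for every $C>0$; see [VH2]. Some o-minimal structures have no mild parametrization [Th].

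Pila [P2] conjectured the following. If $Y\subset I^n$ is definable in $\mathbb R_{\exp}$ and $V$ is algebraic of degree $\beta$, then $Y\cap V$ is covered by $J$ maps that are $(A,C)$-mild, with $J$ and $A$ polynomial in $\beta$ and $C$ depending only on $Y$. His aim was Wilkie's conjecture, which Binyamini, Novikov and Zak [BNZ] later proved using approximate covers instead. Recently Binyamini, Carmon and Novikov [BCN] proved that $\mathbb R_{\exp}$ is sharply o-minimal, and proved an interpolation theorem in $\mathbb R_{\mathrm{an,exp}}$. To my knowledge, neither mild parametrization nor a polynomial bound for $N_r$ was known for general sets definable in $\mathbb R_{\exp}$.

### New results

Let $X\subset T\times[-1,1]^n$ be definable in $\mathbb R_{\mathrm{an,exp}}$, with $\dim X_t\le m$ for all $t\in T$.

**Theorem 1.** *For every $\varepsilon>0$ there is $N$ such that each $X_t$ is covered by at most $N$ real analytic maps $\phi:I^m\to X_t$, depending definably on $t$, with*
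$$|\partial^\alpha\phi|\le\alpha!\,\bigl(\log(e+|\alpha|)\bigr)^{(1+\varepsilon)|\alpha|}\qquad\text{for all }\alpha. \tag{1}$$

For every $C>0$, such maps are $(A,C)$-mild with $A=A(C,\varepsilon)$.

**Theorem 2.** *There is $c$ such that $N_r(X_t)\le c(\log r)^m$ for all $t\in T$ and $r\ge2$.*

Let $\mathbb R^{\mathrm{RE}}$ be the real field with $\exp|_{[0,1]}$ and $\sin|_{[0,1]}$. Let $\mathbb R^{\mathrm{RE}}_{\exp}$ be its expansion by $\exp$, with the format–degree filtration of [BCN].

**Theorem 3.** *If $X$ is definable in $\mathbb R^{\mathrm{RE}}_{\exp}$ with format $\mathcal F$ and degree $D$, one can take $N=\mathrm{poly}_{\mathcal F,\varepsilon}(D)$ and $c=\mathrm{poly}_{\mathcal F}(D)$. In particular, Pila's conjecture holds for every $C>0$.*

The last assertion follows because $V$ is the real zero set of one polynomial of degree at most $2\beta$. Hence $Y\cap V$ has format $O_Y(1)$ and degree $O_Y(\beta)$.

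**Theorem 4 (optimality).** *Let $Y=\{(x,x^{\sqrt2}):x\in I\}$ and $Z_\tau=\{(x,y)\in I^2:xy=\tau\}$.*

1. *There is $c_m>0$ such that, for large $r$ and $\tau=2^{1-r}$, both $N_r(Y^m)$ and $N_r(Z_\tau^m)$ are at least $c_m(\log r)^m$.*
2. *The curve $Y$ is not covered by finitely many maps $I\to Y$ satisfying (1) with $\varepsilon=0$.*

Thus the true order of growth in the problem studied in [CPW, VH1, VH2] is $(\log r)^m$. The upper bound improves on $r^m$ even for semialgebraic families, although our charts, unlike the $C^r$-charts of [BN], are not semialgebraic.

**Corollary 5.** *If $m<n$ and $H\ge16$, the rational points of $X_t$ of height at most $H$ lie on $O_X((\log\log H)^m)$ hypersurfaces of degree at most $(\log H)^{m/(n-m)}$.*

Previously, $(\log H)^{O(1)}$ hypersurfaces were known to suffice, of this degree in $\mathbb R_{\mathrm{an}}^{\mathrm{pow}}$ [CPW] and of degree $O((\log H)^m)$ in $\mathbb R_{\mathrm{an,exp}}$ [BCN].

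Theorem 3 uses the preprints [BCN, Ca]. The other results use only classical theorems.

### Method

The proof has three ideas.

* A small exponential $e^{-d}$ is a fixed, very smooth function of $(\log d)^{-\varepsilon}$, which involves one exponential fewer. So exponentials can be traded for logarithms. This develops the flat substitutions used in [BN, VH2].
* For a family of curves, we obtain charts by substituting bounded definable functions of the parameters into fixed smooth maps. The induction on dimension then only has to parametrize the values of these functions, so it loses no smoothness.
* The number of $C^r$-charts is controlled by the volume of an $m$-dimensional definable set in a box of side $O(\log r)$.

## 2. Conventions and tools

We may assume $\varepsilon=1/K$ with $K$ a positive integer. We treat two settings at once. In both, "definable" refers to $\mathcal S(\exp)$, and an *$\mathcal S$-function* is a function definable in $\mathcal S$.

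**Setting (an).** Here $\mathcal S=\mathbb R_{\mathrm{an}}$. A *constant* depends only on $\varepsilon$ and the given definable data, never on $t$ or $r$.

**Setting (#).** Here $\mathcal S=\mathbb R^{\mathrm{RE}}$, and the data have format $\mathcal F$ and degree $D\ge2$. A *constant* is a number bounded by $D^{O(1)}$, where $O(1)$ depends only on $\mathcal F$ and $\varepsilon$. The following bounds are part of every assertion.

* Definable sets and $\mathcal S$-functions have format $O(1)$ and constant degree.
* Rational exponents have constant numerator and denominator.
* Tuples, lists and compositions of functions have length $O(1)$.

Every construction below has depth $O(1)$, so these bounds persist by the axioms of sharp o-minimality. Theorems 1 and 2 in setting (#) give Theorem 3.

The letter $A$ denotes a constant $\ge1$ that may increase from line to line. *Bounded* means bounded by a constant. *Piecewise* means on each member of a partition of the domain into a constant number of definable sets. Working piecewise, we assume that the functions under discussion have fixed signs.

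Let $P\subset\mathbb R^k\times\mathbb R$ be definable, with coordinates $(t,x)$. A *coefficient* is a definable function of $t$ alone. For a tuple $g$ of definable functions on $P$, let $[g]$ be the set of functions $F(a(t),g)$, where $F$ is an $\mathcal S$-function and $a$ is a tuple of coefficients. Since $\exp|_{[-A,A]}$ is an $\mathcal S$-function,
$$\text{for bounded }h,\qquad h\in[g]\iff e^h\in[g]. \tag{2}$$

An *analytic gate* is an analytic function $G$ on an open subset of some $\mathbb R^p$ with $|\partial^\alpha G|\le A^{|\alpha|+1}\alpha!$ for all $\alpha$. We call $f$ an *analytic function of* $g$ if $f=G(g)$ for such a $G$. This relation is transitive.

Let $\mathcal M$ be a multiplicative group of positive definable functions. A definable function $f$ is *$\mathcal M$-prepared* if $f=0$, or if $f=\pm\mu U$, where $\mu\in\mathcal M$ and $U\ge1/A$ is an analytic function of bounded elements of $\mathcal M$. Three facts are immediate.

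* Products of prepared functions are prepared.
* A bounded prepared function is an analytic function of bounded elements of $\mathcal M$.
* If $f$ is $\mathcal M$-prepared and the elements of $\mathcal M$ involved are $\mathcal M'$-prepared, then $f$ is $\mathcal M'$-prepared.

We use the following results.

**(F1)** Definable choice holds, and cell decomposition holds with a constant number of cells.

**(F2)** Every definable function is piecewise a composition of $\mathcal S$-functions, $\exp$ and $\log$.

**(F3)** Given $f_1,\dots,f_n\in[g,y]$, piecewise there is $\theta\in[g]$ with $y\ne\theta$ everywhere such that all $f_i$ are prepared with respect to
$$\{b\,|y-\theta|^q:\ 0<b\in[g],\ q\in\mathbb Q\}.$$

For (F1) and (F2), see [DMM] in setting (an) and [BCN, Theorem A and §2] in setting (#). In setting (an), (F3) is the subanalytic preparation theorem [LR], in its simultaneous form [Mi]. On pieces where $y\in[g]$ one takes $\theta=y-1$. In §10 we deduce (F3) in setting (#) from [Ca].

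**Lemma 2.1.** *In (F3), suppose $y>0$. Piecewise, either $\log y-\log\Theta$ is bounded for some $0<\Theta\in[g]$, or all $f_i$ are prepared with respect to $\{by^q:0<b\in[g],\ q\in\mathbb Q\}$.*

*Proof.* Let the constant $M\ge4$ bound the absolute values of the exponents that occur. Where $|\theta|\le y/M$, write $|y-\theta|^q=y^q(1-\theta/y)^q$. Where $y\le|\theta|/M$, write $|y-\theta|^q=|\theta|^q(1-y/\theta)^q$. Both expressions are prepared as required. Elsewhere take $\Theta=|\theta|$. ∎

## 3. Logarithmic scales

Lemma 3.2 below is a version of the logarithmic preparation theorem of Lion and Rolin [LR]; see also [DS, BCN]. We prove it because we need both the form of the units and the polynomial bounds.

A *scale of length $l$* is a sequence $x_0,\dots,x_l$ of definable functions on $P$ with
$$x_{j+1}=\log y_j,\qquad y_j=\pm(x_j-\theta_j)>0\qquad(0\le j<l),$$
where the $\theta_j$ are coefficients and the signs are fixed. A *form* is a function
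$$d=a+q_1x_1+\dots+q_lx_l,$$
with $a$ a coefficient and $q_j\in\mathbb Q$. Its *index* is the least $i$ with $q_i\ne0$, if there is one. The functions $e^d$ are the *monomials* of the scale. They belong to $[x_0,\dots,x_{l-1}]$.

A function is *steady* if its oscillation on the fibres $P_t$ is bounded. It then differs by a bounded function from a coefficient, namely its infimum on the fibre.

**Lemma 3.1.** *Let $d$ be a form of index $i$. Suppose $y_j\ge M$ for $i\le j<l$, where $M\ge1+2\sum_{j>i}|q_j/q_i|$. Then increments between two points of one fibre satisfy $|\Delta d|\ge\frac12|q_i|\,|\Delta x_i|$.*

*Proof.* The logarithm is $1/M$-Lipschitz on $[M,\infty)$. Hence $|\Delta x_j|\le|\Delta x_i|/M$ for all $j>i$. ∎

**Lemma 3.2.** *Let $x_0,\dots,x_l$ be a scale.*

**(a)** *Given $f_1,\dots,f_n\in[x_0,\dots,x_l]$, piecewise there is a scale $x_0=x'_0,\dots,x'_{k+1}$ with $k\le l$ such that $[x_0,\dots,x_l]\subset[x'_0,\dots,x'_k]$ and all $f_i$ are prepared with respect to its monomials. In particular, by (2), $\log|f_i|\in[x'_0,\dots,x'_{k+1}]$ if $f_i\ne0$.*

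**(b)** *If one of $x_1,\dots,x_l$ is steady, then piecewise $[x_0,\dots,x_l]\subset[x'_0,\dots,x'_k]$ for a scale with $x'_0=x_0$ and $k<l$.*

*Proof.* We induct on $l$. For $l=0$, (a) is (F3) and (b) is empty. Let $l\ge1$.

(b) Suppose $x_j$ is steady. Then $x_j-a=\log(e^{-a}y_{j-1})$ is bounded for some coefficient $a$, so $x_j\in[x_{j-1}]$ by (2). Thus the following holds for $i=j$:

> piecewise, $x_0,\dots,x_i\in[x'_0,\dots,x'_k]$ for a scale with $x_0'=x_0$ and $k<i$.

If it holds for some $i<l$, apply (a) to the shorter scale and the function $y_i$. This gives the statement for $i+1$. So it holds for $i=l$.

(a) Apply Lemma 2.1 with $g=(x_1,\dots,x_l)$ and $y=y_0=e^{x_1}$.

Suppose first that the $f_i$ are prepared with respect to $\{be^{qx_1}\}$. Apply (a) to the scale $x_1,\dots,x_l$ and the functions $b$ that occur. Putting $x_0$ in front of the resulting scale finishes this case.

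Otherwise $x_1-\log\Theta$ is bounded, with $\Theta\in[x_1,\dots,x_l]$. Apply (a) to $\Theta$ in the same way. We obtain a scale $x_0,x'_1=x_1,x_2',\dots,x'_{k+1}$ with $k\le l$ and a bounded form of index $1$. Choose a constant $M$ for this form as in Lemma 3.1.

On a piece where $y'_j<M$ for some $1\le j\le k$, the function $x'_j$ is steady. On the remaining piece $x_1$ is steady, by Lemma 3.1. In both cases (b) applies to $x_0,x'_1,\dots,x'_k$, and we finish by (a) for a shorter scale. ∎

## 4. Flat gates

For $G$ analytic near $a\in\mathbb R^p$, put
$$\|G\|^r_{a,s}=\sum_{|\alpha|\le r}\frac{|\partial^\alpha G(a)|}{\alpha!}\,s^{|\alpha|},$$
omitting $r$ when $r=\infty$. These majorant seminorms are submultiplicative, and $\|G-G(a)\|_{a,\eta s}\le\eta\|G\|_{a,s}$ for $\eta\le1$. Moreover, if $a=h(u)$ and $\|h_i-a_i\|^r_{u,\sigma}\le s$ for all $i$, then
$$\|G\circ h-G(a)\|^r_{u,\sigma}\le\|G-G(a)\|^r_{a,s}. \tag{3}$$

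Let $W\subset\mathbb R^p$ be open. A definable analytic function $c:W\to[1,\infty)$ is *tempered* if
$$\|c\|_{a,s}\le A\,c(a)\qquad\text{for all }a\in W,\text{ with }s=c(a)^{-\varepsilon}/A.$$
For example, $z^{-K}$ is tempered on $I$, because its norm at radius $z/2$ is $2^Kz^{-K}$.

A *balanced sum* is a function $d=\sum_j\lambda_je^{c_j}$, with tempered $c_j$ and bounded real numbers $\lambda_j$, such that
$$d\ge1\quad\text{and}\quad\sum_je^{c_j}\le Ad\qquad\text{on }W.$$
We then call $e^{-d}$ a *flat gate*. A *gate* is an analytic gate or a flat gate.

**Lemma 4.1.** *For a balanced sum $d$ there is a constant $A$ such that, for $a\in W$ and $s(a)=A^{-1}(\log(e+d(a)))^{-1-\varepsilon}$,*
$$\|d-d(a)\|_{a,s(a)}\le d(a)/2,\qquad\|e^{-d}\|_{a,s(a)}\le e^{-d(a)/2}.$$
*In particular, $d$ is tempered.*

*Proof.* Choose $\eta>0$, with $1/\eta$ a constant, such that $(e^\eta-1)\sum|\lambda_j|e^{c_j}\le d/2$ on $W$. By submultiplicativity,
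$$\max_j\|c_j-c_j(a)\|\le\eta\ \Longrightarrow\ \|d-d(a)\|\le\tfrac12d(a)\ \Longrightarrow\ \|e^{-d}\|\le e^{-d(a)/2}. \tag{4}$$
For $s\le c_j(a)^{-\varepsilon}/A$, temperedness gives $\|c_j-c_j(a)\|_{a,s}\le As\,c_j(a)^{1+\varepsilon}$. Also $c_j(a)\le\log(Ad(a))$. So the hypothesis of (4) holds at radius $s(a)$ for a suitable constant. Finally, $s(a)\ge d(a)^{-\varepsilon}/A$ for a larger constant. ∎

Let $g$ be a bounded definable tuple on a definable set. A tuple $f$ is *computed from $g$* if its components belong to a finite list of definable functions, called *nodes*, with the following property. Each node is either a component of $g$ or equals $G(h_1,\dots,h_p)$, where $G$ is a gate and $(h_1,\dots,h_p)$ is a tuple of earlier nodes taking values in the domain of $G$.

This relation is transitive and is preserved by definable pullback. The value of $f$ at a point depends only on the value of $g$ there.

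Put $\Lambda_k=(\log(e+k))^{1+\varepsilon}$.

**Lemma 4.2.** *Let $h$ on $T\times I^m$ be computed from the coordinates $u_1,\dots,u_m$ and bounded definable functions of $t$. Then $h$ is analytic in $u$, and $|\partial_u^\alpha h|\le\alpha!\,(A\Lambda_{|\alpha|})^{|\alpha|}$ for $\alpha\neq0$.*

*Proof.* For $k\ge1$ and $d\ge0$ we have
$$\log(e+d)\le(1+d/k)\log(e+k),\qquad(1+d/k)^{2k}\le16^ke^{d/2}.$$
With Lemma 4.1, these give
$$\sum_{|\alpha|=k}|\partial^\alpha G|/\alpha!\le(A\Lambda_k)^k\qquad(k\ge1)$$
for flat gates. The same bound holds for analytic gates.

If $k\le r$ and $s\le1/(2A\Lambda_r)$, then $(A\Lambda_ks)^k\le A\Lambda_ks\,2^{1-k}$. Summing over $k$ and enlarging $A$, we find that for all $r$,
$$\|G-G(a)\|^r_{a,s}\le As\qquad\text{whenever }s\le1/(A\Lambda_r).$$
For fixed $t$ the inputs have this property too. By (3) it passes to every node, with a larger $A$. Now take $r=|\alpha|$ and $s=1/(A\Lambda_r)$. ∎

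## 5. One variable with parameters

**Proposition 5.1.** *Every bounded definable tuple $f$ on $P\subset\mathbb R^k\times\mathbb R$ is piecewise computed from bounded coefficients and a single bounded definable function $z$.*

*Proof.* **Step 1: removing exponentials.** By (F2), we may assume that $f$ is built from $t,x$ using $\mathcal S$-functions, logarithms, and exponentials $w_1,\dots,w_p$, listed in order of construction. Let $\mathcal L_i$ be the class of functions obtained piecewise from coefficients and $x,w_1,\dots,w_i$ using $\mathcal S$-functions and logarithms. Then $\log w_i\in\mathcal L_{i-1}$. Fix $i\ge1$ and put
$$w=w_i,\qquad\mathcal M=\{bw^q:\ 0<b\in\mathcal L_{i-1},\ q\in\mathbb Q\}.$$

We claim that every $h\in\mathcal L_i$ piecewise lies in $[g,w]$ for a tuple $g$ from $\mathcal L_{i-1}$, and is piecewise $\mathcal M$-prepared.

Suppose $h\in[g,w]$ and apply Lemma 2.1. In its first case,
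$$w=\Theta\exp(\log w-\log\Theta)\in\mathcal L_{i-1}$$
by (2), so $h\in\mathcal L_{i-1}$. Thus $h$ is $\mathcal M$-prepared in both cases. If $h=\pm bw^qU$, then
$$\log|h|=\log b+q\log w+\log U.$$
By (2), this lies in $[g',w]$ for a larger tuple $g'$ from $\mathcal L_{i-1}$. The claim follows by induction on the construction of $h$.

Consequently a bounded element of $\mathcal L_i$ is piecewise an analytic function of bounded elements of $\mathcal M$. Each of these equals $Ae^{-d}$ with $d\in\mathcal L_{i-1}$ and $d\ge3$. Now
$$e^{-d}=\exp\bigl(-\exp(\zeta^{-K})\bigr),\qquad\zeta=(\log d)^{-\varepsilon}\in\mathcal L_{i-1},\qquad0<\zeta<1.$$
This is a flat gate applied to $\zeta$. By descending induction on $i$, the tuple $f$ is piecewise computed from a bounded tuple in $\mathcal L_0$.

By repeated use of Lemma 3.2(a), we may therefore assume that $f$ lies in $[x_0,\dots,x_l]$ for a scale. We treat such tuples by induction on $l$.

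**Step 2: removing cancellation.** By Lemma 3.2(a), we may assume that the scale extends to $x_{l+1}$ and that $f=(e^{-d})_{d\in\mathcal D}$. Here $\mathcal D$ is a finite set of forms in $x_1,\dots,x_{l+1}$ with $e^{-d}$ bounded. This tuple still lies in $[x_0,\dots,x_l]$. By Lemma 3.2(b) and induction, we may discard every piece on which one of $x_1,\dots,x_l$ is steady.

We shall modify the data and choose a function $y_{l+1}=\pm(x_{l+1}-\theta_{l+1})$ so that
$$\begin{aligned}
&y_j\ge3&&(1\le j\le l+1),\\
&y_{j+1}\le A\log y_j&&(1\le j\le l),\\
&y_i\le A(1+|d|)&&(d\in\mathcal D\text{ of index }i).
\end{aligned}\tag{5}$$
If $l=0$, only part (iii) below is needed.

*(i) Indices less than $l$.* Choose a constant $M\ge3$ as in Lemma 3.1 for all forms in $\mathcal D$. If $y_j<M$ on a piece, then $x_j$ is steady there. So we may assume $y_1,\dots,y_l\ge M$. Add the positive forms $x_2,\dots,x_l$ to $\mathcal D$.

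Consider a piece on which $|d|\le|q_i|y_i/6$ for some $d\in\mathcal D$ of index $i\le l$. By Lemma 3.1, two values $y,y^*$ of $y_i$ on one fibre satisfy $|y-y^*|\le(y+y^*)/3$. Their ratio is therefore at most $2$, and $x_{i+1}$ is steady.

If $i<l$, we discard the piece. This gives the last line of (5) for indices less than $l$. It also holds for index $l$, except on pieces where $x_{l+1}$ is steady.

*(ii) Index $l$.* Consider a piece where $x_{l+1}$ is steady. After subdivision there is a coefficient $a>0$ with $1\le y_l/a\le1+1/M'$, where the constant $M'\ge1$ bounds all $|q_{l+1}|$. Let $\tilde d$ be obtained from $d$ by replacing $x_{l+1}$ with $\log a$. Then $|d-\tilde d|\le1$, and
$$e^{-d}=e^{-\tilde d}(y_l/a)^{-q_{l+1}}$$
is an analytic function of $e^{-\tilde d}$ and $y_l/a$.

Each $\tilde d$ of index $l$ equals $q_l(x_l-\zeta)$ for a coefficient $\zeta$. Piecewise, let $\zeta^*$ be the nearest to $x_l$ among these coefficients and $\theta_l$. Put
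$$\tilde y_l=|x_l-\zeta^*|+3,\qquad\tilde x_{l+1}=\log\tilde y_l.$$
Piecewise, $x_0,\dots,x_l,\tilde x_{l+1}$ is a scale. Since $\tilde y_l\le y_l+3\le2y_l$, the monomial $\tilde y_l/a$ is bounded. Moreover, $y_l/a$ equals $\pm\tilde y_l/a$ plus a bounded coefficient.

We may therefore replace $y_l$, $x_{l+1}$ and $\mathcal D$ by
$$\tilde y_l,\qquad\tilde x_{l+1},\qquad\{\tilde d:d\in\mathcal D\}\cup\{\log a-\tilde x_{l+1}\}.$$
The last line of (5) now holds for all indices at most $l$. Applied to the forms $x_2,\dots,x_l$, it gives the second line for $j<l$.

*(iii) Index $l+1$.* Each form of this index equals $q_{l+1}(x_{l+1}-\zeta)$ for a coefficient $\zeta$. Piecewise, let $\zeta^*$ be the nearest to $x_{l+1}$ among these coefficients and $0$. Put $y_{l+1}=|x_{l+1}-\zeta^*|+3$. All of (5) now holds.

**Step 3: building the gates.** Dividing each $e^{-d}$ by a constant, we may assume $d\ge2$. If $d$ has no index, then $e^{-d}$ is a bounded coefficient. Otherwise let $i$ be its index, and write
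$$\log y_j=\theta_{j+1}\pm y_{j+1}\quad(1\le j\le l),\qquad d=a_d+\sum_{j=i}^{l+1}\pm q_jy_j, \tag{6}$$
with $a_d$ a coefficient.

Write each coefficient $\kappa$ among the $\theta_{j+1}$ and $a_d$ as $\kappa^+-\kappa^-$, where $\kappa^\pm=3+\max(\pm\kappa,0)$. By (5) and (6), for a suitable constant $A$,
$$\begin{aligned}
&\log y_j>1,&&y_{j+1}+\theta_{j+1}^++\theta_{j+1}^-<A\log y_j,\\
&d>1,&&a_d^++a_d^-+\textstyle\sum_{j\ge i}y_j<Ad.
\end{aligned}\tag{7}$$

Take as inputs $z=(\log y_{l+1})^{-\varepsilon}$ and the coefficients $b_\kappa^\pm=(\log\kappa^\pm)^{-\varepsilon}$. All take values in $I$.

Now regard these inputs as independent variables in $I$. The formulas
$$y_{l+1}=\exp(z^{-K}),\qquad\kappa^\pm=\exp\bigl((b_\kappa^\pm)^{-K}\bigr),$$
together with (6), define $y_l,\dots,y_1$ and the $d$ as definable analytic functions of them. Let $W$ be the open set where (7) holds. It contains all actual values of the inputs.

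On $W$, the functions $\log y_{l+1}$ and $\log\kappa^\pm$ are tempered. By (7), Lemma 4.1 and descending induction on $j$, each $\log y_j$ is a balanced sum and hence tempered. Then each $d$ is a balanced sum. So each $e^{-d}$ is a flat gate applied to the inputs. ∎

## 6. Proof of Theorem 1

**Proposition 6.1.** *Let $f$ be a bounded definable tuple on $P\subset\mathbb R^k\times\mathbb R^m$. There are a constant number of definable maps $\xi_i:T_i\times I^m\to P$, with $T_i\subset\mathbb R^k$, preserving the coordinate $t$, such that:*

1. *$\phi_i=f\circ\xi_i$ is computed from $u_1,\dots,u_m$ and bounded definable functions of $t$;*
2. *$f(t,P_t)=\bigcup_{i:\,t\in T_i}\phi_i(t,I^m)$ for every $t$.*

No continuity is required of the $\xi_i$.

*Proof.* Let $m=1$, and work on one piece from Proposition 5.1. Decompose the image of $(t,z)$ into cells. Over its base $T_i$, a cell has fibres
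$$\{a_0(t)+(a_1(t)-a_0(t))u:\ u\in I\},$$
with bounded coefficients $a_0\le a_1$. By definable choice, choose $\xi_i$ with $z\circ\xi_i=a_0+(a_1-a_0)u$. This is an analytic function of $a_0,a_1,u$, which gives the first assertion. The second holds because $f$ depends only on $(t,z)$.

Let $m>1$. Apply the case $m=1$ with $(t,x_1,\dots,x_{m-1})$ as the parameters. We get sets $P_i'\subset\mathbb R^k\times\mathbb R^{m-1}$ and maps $\xi_i:P'_i\times I\to P$. Each $f\circ\xi_i$ is computed from $u_m$ and a bounded definable tuple $b_i$ on $P'_i$.

Apply the induction hypothesis to $b_i$, obtaining maps $\xi'_{ij}$, and use the maps
$$(t,u',u_m)\longmapsto\xi_i\bigl(\xi'_{ij}(t,u'),u_m\bigr).$$
The first assertion follows by transitivity. The second holds because $f(\xi_i(p,u_m))$ depends only on $(b_i(p),u_m)$, and the maps $b_i\circ\xi'_{ij}$ attain all values of $b_i$ over each $t$. ∎

By cell decomposition, $X$ is a union of a constant number of sets $\{(t,f(t,x)):(t,x)\in P\}$ with $P\subset\mathbb R^k\times\mathbb R^m$. Apply Proposition 6.1 and Lemma 4.2. Cover $I^m$ by a constant number of open subcubes of side $1/A$, and rescale each to $I^m$. This gives (1) and proves Theorem 1. ∎

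## 7. Proof of Theorem 2

Take $\varepsilon=1/(12m)$. Fix $t$ and one of the maps $\phi:I^m\to X_t$ from Proposition 6.1, together with its nodes. Put
$$L=\log r,\qquad\rho=1/\lceil L^{2/3}\rceil.$$
We cover $I^m$ by at most $AL^m$ open parallelepipeds contained in $I^m$, on each of which $\phi$ becomes a $C^r$-chart after affine rescaling.

By Lemma 4.2, cubes of side $1/(A\Lambda_r)$ always have this property. They suffice when $L$ is bounded. So we may assume that $L$ exceeds any given constant.

For each node $G(h_1,\dots,h_p)$ given by a flat gate $G=\exp(-\sum\lambda_je^{c_j})$, consider the functions $\gamma=c_j(h_1,\dots,h_p)$ on $I^m$. Let $\Gamma$ be the list of all these functions. They are definable, uniformly in $t$. The nodes have bounded first and second derivatives, so temperedness gives
$$\gamma\ge1,\qquad|\nabla\gamma|\le A\gamma^{1+\varepsilon},\qquad|\nabla^2\gamma|\le A\gamma^{1+2\varepsilon}. \tag{8}$$

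The next lemma reduces the control of $r$ derivatives to a condition on first derivatives.

**Lemma 7.1.** *There is a constant $A_0\ge1$ such that the following holds for $L\ge A_0$. Let $u\in I^m$, and let $B$ be an $m\times m$ matrix whose columns $B_i$ satisfy $|B_i|\le\rho$ and*
$$|\nabla\gamma(u)\cdot B_i|\le1/A_0\qquad\text{for all }\gamma\in\Gamma\text{ with }\gamma(u)\le3L.$$
*Then the Taylor coefficients of $v\mapsto\phi(u+Bv)$ at $0$, up to order $r$, have absolute value at most $1$.*

*Proof.* Work with power series in $v$ truncated at degree $r$, normed by the sum of the absolute values of the coefficients. A superscript $\ge2$ denotes the part of degree at least two.

For a node $h$, let $J_h$ be the series of $h(u+Bv)-h(u)$. Its linear part has norm at most $A\rho$. We show by induction along the nodes that
$$\|J_h^{\ge2}\|\le A\rho^2, \tag{9}$$
with constants independent of $A_0$. Then $\|J_h\|\le A\rho\le1$, which proves the lemma, since also $|\phi|\le1$.

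The inputs satisfy (9). Let $h=G(h_1,\dots,h_p)$, $a=(h_i(u))_i$ and $J=(J_{h_i})_i$. By induction, $\|J_{h_i}\|\le A_1\rho$ and $\|J_{h_i}^{\ge2}\|\le A_1\rho^2$ for a constant $A_1\ge1$. For any $F$ analytic near $a$, separating its linear terms from its higher terms gives
$$\|F(a+J)^{\ge2}\|\le(A_1\rho/s)^2\,\|F\|^r_{a,s}\qquad\text{if }A_1\rho\le s\le1. \tag{10}$$
For an analytic gate, (10) with $s=1/A$ proves (9).

Let $G=e^{-d}$ be a flat gate, and put $\delta=d(a)$. There are three cases.

*Case $\delta\le L$.* The radius $s(a)$ of Lemma 4.1 exceeds $A_1\rho$, and $s(a)^{-2}e^{-\delta/2}\le A$. So (10) proves (9).

*Case $\delta\ge r^2$.* Let $s=1/A$, with $A$ as in Lemma 4.1. Then
$$\|G\|^r_{a,s}\le(s/s(a))^r\,e^{-\delta/2}\le(\log(e+\delta))^{2\sqrt\delta}\,e^{-\delta/2}.$$
The right side is bounded, so (10) again proves (9).

*Case $L<\delta<r^2$.* Here $c_j(a)\le\log(Ar^2)\le3L$ for every $j$. By hypothesis, the linear part of $c_j(a+J)$ has norm at most $m/A_0$. By (10) with $s=(3L)^{-\varepsilon}/A$, its part of degree at least two has norm at most
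$$A\rho^2L^{1+2\varepsilon}\le AL^{-1/6}.$$
For a large constant $A_0$ we thus have $\|c_j(a+J)-c_j(a)\|\le\eta$, with $\eta$ as in (4). The implications in (4) use only submultiplicativity. Hence
$$\|G(a+J)\|\le e^{-\delta/2}\le e^{-L/2}\le\rho^2.\qquad∎$$

Divide $[0,1]^m$ into closed cubes $Q$ of side $\rho$. Call $Q$ *inner* if the concentric cube $3Q$ lies in $I^m$.

**The boundary layer.** At most $4m\rho^{1-m}$ cubes are not inner. Cover their parts in $I^m$ by open subcubes of $I^m$ of side $1/(A\Lambda_r)$. This takes at most $A\rho\Lambda_r^m\le AL^m$ cubes.

**An inner cube.** Let $Q$ be inner, with centre $o$, and put
$$\Gamma_Q=\{\gamma\in\Gamma:\gamma(o)\le4L\}.$$
By (8), $\gamma^{-\varepsilon}$ has bounded gradient, so it varies by at most $A\rho$ on $3Q$. Since $L$ is large, throughout $3Q$ we have $\gamma\le5L$ for $\gamma\in\Gamma_Q$, and $\gamma>3L$ for $\gamma\notin\Gamma_Q$.

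Define
$$\Psi(u)=\bigl(u/\rho,\ (\gamma(u))_{\gamma\in\Gamma_Q}\bigr),\qquad|w|_u=|\mathrm D\Psi(u)w|.$$
Then $|\cdot|_u$ is a Euclidean norm, and $|w|_u\ge|w|/\rho$. By (8), for $u\in3Q$,
$$\|\mathrm D\Psi(u)-\mathrm D\Psi(o)\|\le A\rho L^{1+2\varepsilon}\le\frac1{2\rho}.$$
Therefore $\frac12|w|_o\le|w|_u\le2|w|_o$ on $3Q$.

In the Euclidean structure $|\cdot|_o$, take the open cubes of side $\kappa=1/(2mA_0)$ centred at the points of a cubical lattice of mesh $\kappa/2$. Keep those that meet $Q$. Their ordinary diameter is at most $\rho$, so they lie in $3Q$. Their edges satisfy $|B_i|_u\le1/A_0$ at every $u\in3Q$. By Lemma 7.1, each gives a $C^r$-chart.

Let $\operatorname{Jac}\Psi$ be the $m$-dimensional Jacobian. Comparing volumes for $|\cdot|_o$, the number of these parallelepipeds is at most
$$A\rho^m\operatorname{Jac}\Psi(o)\le A\int_Q\operatorname{Jac}\Psi.$$

**Summation.** Fix one of the boundedly many possibilities for $\Gamma_Q$, and let $\Omega$ be the union of the corresponding inner cubes. By the Cauchy–Binet formula,
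$$\operatorname{Jac}\Psi\le\sum_E|\det\mathrm D\Psi_E|,$$
where $\Psi_E$ runs over the choices of $m$ components of $\Psi$.

Each $\Psi_E$ maps $\Omega$ into $[0,5L]^m$. A point of $I^m$ where $\det\mathrm D\Psi_E\ne0$ is isolated in its fibre. By (F1), the number of such points in a fibre is bounded independently of $t$ and $\rho$. The area formula gives
$$\int_\Omega\operatorname{Jac}\Psi\le AL^m.$$
This proves Theorem 2. ∎

## 8. Proof of Theorem 4

**Part 1.** The argument adapts to finite smoothness the complex analytic obstruction for hyperbolas in [Y2, BN].

Let $(f,g)$ be the components of a $C^r$-chart in one factor $Y$ or $Z_\tau$. Fix a point $u$ with $f(u)\ge e^{-\sqrt r}$, and a coordinate direction. Let $R(w)$ and $S(w)$ be the Taylor polynomials of degree $r$ of $f$ and $g$ at $u$ in that direction. Their coefficients have absolute value at most $1$, so $|R|,|S|\le2$ for complex $|w|\le1/2$.

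We claim that for large $r$, the polynomial $R$ has no zero in $|w|<1/24$.

For $Z_\tau$, the polynomial $RS-\tau$ vanishes to order $r+1$ at $0$. On $|w|\le1/4$ this gives
$$|RS-\tau|\le\sum_{k>r}(k+1)4^{-k}\le2^{-r}<\tau,$$
and the claim follows.

For $Y$, we have $fg'=\sqrt2f'g$. So $RS'-\sqrt2R'S$ vanishes to order $r$, and its $k$-th coefficient is $O((k+1)^2)$. Hence its modulus is at most $2^{-r}$ on $|w|\le1/4$.

Also $|R(0)S(0)|\ge e^{-3\sqrt r}$. Cartan's minimum modulus estimate [Le, Ch. I, Theorem 11] gives a circle about $0$, with radius in $[1/24,1/12]$, on which $|RS|\ge e^{-C\sqrt r}$ for an absolute constant $C$. Let $n_R,n_S\le r$ count the zeros of $R,S$ inside it. Integrating $S'/S-\sqrt2R'/R$ around the circle gives
$$|n_S-\sqrt2\,n_R|\le2^{-r}e^{C\sqrt r}.$$
If $n_R\ne0$, then $|n_S^2-2n_R^2|\ge1$, so the left side is at least $1/(3r)$. Thus $n_R=0$ for large $r$, proving the claim.

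The function $\log(e/|R|)$ is therefore positive and harmonic on $|w|<1/24$. Harnack's inequality gives
$$|\partial_if(u)|\le48f(u)\log(e/f(u)).$$
Put $\psi(x)=\min\{\log\log(e/x),\frac12\log r\}$. It follows that $\psi\circ f$ is $48\sqrt m$-Lipschitz on $I^m$.

Apply $\psi$ to the first coordinate of each of the $m$ factors. The image of the whole set contains $(0,\frac12\log r)^m$, while the image of each chart has diameter $O_m(1)$. Comparing volumes proves part 1.

**Part 2.** In a finite cover, some chart $(f,g)$ has $\inf f=0$. Its derivatives are bounded, so it extends smoothly to $[0,1]$, with $f=g=0$ at an endpoint.

Since $\sum1/(k\log k)$ diverges, the Denjoy–Carleman theorem shows that the class (1) with $\varepsilon=0$ is quasianalytic. So $f$ and $g$ vanish at that endpoint to finite positive integer orders. This contradicts $g=f^{\sqrt2}$. ∎

## 9. Proof of Corollary 5

We use the determinant method of [BP]. Put
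$$\beta=\lfloor(\log H)^{m/(n-m)}\rfloor,\qquad r=\binom{n+\beta}{n}.$$
Theorem 2 gives $O((\log\log H)^m)$ $C^r$-charts. It suffices to find $\delta=\delta(m,n)>0$ such that, for each chart $\phi$, the rational points of height at most $H$ in the image of a cube of side $\delta$ lie on one hypersurface of degree at most $\beta$.

Let $k$ be maximal such that there are at most $r/2$ monomials of degree less than $k$ in $m$ variables. Then
$$r\ge k\gg_{m,n}\beta^{n/m}\gg_{m,n}\beta\log H.$$
For $|\mu|\le\beta$ we have $\|\phi^\mu\|^r_{u,1/2}\le2^{m\beta}$ at every $u$. So on the cube, $\phi^\mu$ differs from a polynomial of degree less than $k$ by at most
$$\omega=2^{m(\beta+1)}(4\delta)^k.$$
For small $\delta(m,n)$ we have $r\,\omega^{1/2}<H^{-n\beta}$.

Take any $r$ points $u_\nu$ of the cube. The $r\times r$ matrix $(\phi^\mu(u_\nu))$ has norm at most $r$ and is within $r\omega$ of a matrix of rank at most $r/2$. By considering singular values, its determinant has modulus at most
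$$r^r\omega^{r/2}<H^{-n\beta r}.$$
If the points $\phi(u_\nu)$ are rational of height at most $H$, the determinant is rational with denominator at most $H^{n\beta r}$, so it vanishes. The monomials of degree at most $\beta$ are therefore linearly dependent on the set of all such points. ∎

## 10. Preparation with polynomial bounds

It remains to prove (F3) in setting (#). We use the complex cells of [BN, BCN2]. The factorization and Laurent expansion below follow [BN].

A *complex cell* $\mathcal C$ is defined by successive conditions of the form
$$z_j=0,\qquad|z_j|<|R_j|,\qquad\text{or}\qquad|r_j|<|z_j|<|R_j|.$$
The radii are nowhere zero holomorphic functions of $z_{<j}$ with $|r_j|<|R_j|$. In the last case, one of $r_j=0$ and $R_j=\infty$ is also allowed.

The extension $\mathcal C^{1/2}$ replaces $r_j,R_j$ by $r_j/2,2R_j$. The original radii must keep the stated properties on the extended base. For a real cell the radii are real at real points. The set $\mathbb R_+\mathcal C$ consists of the points whose coordinates are positive, apart from those that vanish identically.

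We use [Ca, Theorem C], applied to an indicator function, in the following form.

> Every $\mathcal S$-definable set is the union of a constant number of sets $\varphi(\mathbb R_+\mathcal C)$. Here $\mathcal C$ is a real complex cell, and $\varphi$ is a real holomorphic map on $\mathcal C^{1/2}$, both $\mathcal S$-definable with format $O(1)$ and constant degree. Each component has the form $\varphi_j=\pm z_j^{q_j}+\vartheta_j(z_{<j})$ with $q_j\in\mathbb Z\setminus\{0\}$, and vanishes either identically or nowhere.

It suffices to prove (F3) for $\mathcal S$-functions $f_i(s,y)$ of independent variables $(s,y)\in\mathbb R^{\ell-1}\times\mathbb R$, and then substitute. Apply the quoted result to the graph of $(f_1,\dots,f_n)$. The last $n$ fibres of each cell are points, and we omit them. Each $f_i\circ\varphi$ then extends to a definable holomorphic function $F$ on $\mathcal C^{1/2}\subset\mathbb C^\ell$, which vanishes identically or nowhere.

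On $\varphi(\mathbb R_+\mathcal C)$, the coordinates $z_{<\ell}$ are $\mathcal S$-functions of $s$. If the last fibre is a point, then so is $y$, and (F3) is trivial. Otherwise $z_\ell=|y-\theta(s)|^{1/q_\ell}$ for an $\mathcal S$-function $\theta$. The integer $q_\ell$ is bounded, by (F1). Assume that $F$ is nowhere zero.

**Factorization.** Let $\alpha_\ell$ be the winding number of $F$ around the last fibre, taken to be zero for a disc or a point. Restrict $Fz_\ell^{-\alpha_\ell}$ to a section over the base, given by $z_\ell=0$ or by a radius, and continue inductively. This gives $F=z^\alpha e^h$ with $h$ holomorphic.

On a connected definable set, a continuous argument of a nowhere zero definable function has bounded oscillation. Indeed, the set splits into a constant number of cells on which the real and imaginary parts have fixed signs. Applied to circles with a point removed, this bounds $\alpha$. Applied to $Fz^{-\alpha}$, it gives $|\operatorname{Im}h|\le B$ for a suitable branch and a constant $B$.

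**Expansion.** Write $h=\sum_{k\in\mathbb Z}h_k(z_{<\ell})z_\ell^k$. The Fourier coefficients of $\operatorname{Im}h$ on the circle $|z_\ell|=\varrho$ give
$$|\operatorname{Im}h_0|\le B,\qquad|h_k\varrho^k-\overline{h_{-k}}\,\varrho^{-k}|\le2B\quad(k\ge1).$$
Rewrite the series as
$$h=h_0+\sum_{k\ge1}h_k^+\Bigl(\frac{z_\ell}{2R_\ell}\Bigr)^k+\sum_{k\ge1}h_k^-\Bigl(\frac{r_\ell}{2z_\ell}\Bigr)^k.$$
Let $\varrho$ tend to the two extreme radii of the extended fibre. A sum whose radius is absent, zero or infinite vanishes. In all cases $|h_k^\pm|\le2B+4^{-k}|h_k^\mp|$, and hence $|h_k^\pm|\le3B$.

Repeat this for $h_0$ and the $h_k^\pm$ on the base, noting that a mean over a circle does not increase a supremum. On $\mathcal C$ we obtain
$$h=v_0+\sum_{\nu\ne0}v_\nu\mu^\nu,\qquad|v_\nu|\le3^\ell B.$$
Here $\mu$ lists the at most $2\ell$ functions $z_j/(2R_j)$ and $r_j/(2z_j)$ that occur. All have modulus less than $1/2$ on $\mathcal C$.

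The series $V(w)=\sum_{\nu\ne0}(\operatorname{Re}v_\nu)w^\nu$ is an analytic gate on the real cube $\max_j|w_j|<2/3$. On $\mathbb R_+\mathcal C$,
$$|F|=e^{\operatorname{Re}v_0}z^\alpha e^{V(\mu)}.$$
Thus $V(\mu)$ is definable and bounded. Piecewise it lies in an interval $[a,a+1]$ with $a\in\mathbb Z$. Then $U=e^{V(\mu)-a}$ takes values in $[1,e]$ and is an analytic function of $\mu$.

Up to sign, $e^{a+\operatorname{Re}v_0}z^\alpha$ and the components of $\mu$ have the form $b(s)|y-\theta(s)|^q$, with $b$ a positive $\mathcal S$-function. The centre $\theta$ is the same for all $f_i$. This proves (F3) in setting (#) and completes the proof of Theorem 3. ∎
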